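\documentclass[a4paper]{amsart}
\usepackage{amssymb,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exa}[thm]{Example}

\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bC}{\mathbf C}
\newcommand{\bG}{\mathbf G}
\newcommand{\bK}{\mathbf K}
\newcommand{\bL}{\mathbf L}
\newcommand{\bT}{\mathbf T}
\newcommand{\bU}{\mathbf U}
\newcommand{\bY}{\mathbf Y}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\FF}{\mathbb F}
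\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}

\begin{document}

\title{Rationality of blocks of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound the degree of the field of definition of an $\ell$-block of an arbitrary finite group in terms of the sectional rank $r$ of its defect groups alone. There is an integer $n(r)=e^{O(r)}$, independent of $\ell$, such that every such block is basic Morita equivalent to a block whose irreducible characters are all fixed by the $n(r)$-th power of the Frobenius automorphism. Hence Morita Frobenius numbers and strong Frobenius numbers are at most $n(r)$. This is a form of Kessar's rationality conjecture which is uniform in the prime and in the order of the defect group. The main step extends the Bonnaf\'e--Dat--Rouquier equivalence, for all primes, to finite groups having a component of Lie type.
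\end{abstract}

\maketitle

\section{Introduction and Main Results}

Throughout, $\ell$ is a prime, $k=\overline{\FF}_\ell$, and $\cO$ is the ring of Witt vectors of $k$. We write $\sigma$ for the automorphism of $\QQ^{\mathrm{ab}}$ which raises roots of unity of $\ell'$-order to the $\ell$-th power and fixes those of $\ell$-power order. The \emph{sectional rank} of a finite $\ell$-group is the least $r$ such that each of its subgroups can be generated by $r$ elements. Put $\Lambda(m)=\mathrm{lcm}(1,\dots,m)$. Further terminology is explained in Section~\ref{sec:prelims}.

\begin{thm}\label{thm:main}
There is a positive integer $c$ with the following property. For $r\geq1$ put
\[ n(r)=c\,\Lambda(cr)^5 . \]
Let $\ell$ be any prime, $G$ any finite group, and $B$ a block algebra of $\cO G$ whose defect groups have sectional rank at most $r$. Then $B$ is basic Morita equivalent to a block algebra, of some finite group, all of whose irreducible characters are fixed by $\sigma^{n(r)}$.
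\end{thm}

By Chebyshev's estimate, $n(r)=e^{O(r)}$. The new block has the same defect groups and the same fusion system as $B$. The proof uses the classification of finite simple groups. It gives a computable value of $c$, which we do not try to estimate.

The background is Donovan's conjecture, according to which a finite $\ell$-group $D$ is the defect group of only finitely many blocks up to Morita equivalence. Kessar \cite{Ke} showed that over $k$ this amounts to a bound on Cartan invariants together with the following statement.

\begin{conj}[Rationality Conjecture \cite{Ke}]\label{conj:rat}
The Morita Frobenius number of a block with defect group $D$ is bounded in terms of $|D|$.
\end{conj}

Farrell and Kessar \cite{FK} settled the case of quasi-simple groups, where they obtained the bound $4$ for Morita Frobenius numbers and $4|D|^2!$ for strong Frobenius numbers. When $D$ is abelian, such bounds feed into the reductions of Donovan's conjecture in \cite{EL,EEL}. For arbitrary finite groups there is no absolute bound. Benson and Kessar \cite{BK} found blocks with Morita Frobenius number $2$, and Eisele and Livesey \cite{EiL} showed that every positive integer occurs. Theorem~\ref{thm:main} shows that large values are only possible in large rank.

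\begin{thm}\label{thm:mf}
Let $B$ be a block algebra of $\cO G$ whose defect groups have sectional rank at most $r$, and let $n=n(r)$.
\begin{enumerate}[\rm(i)]
\item The Morita Frobenius numbers of $B$ and $k\otimes_\cO B$ divide $n$.
\item The strong Frobenius number of $B$ is at most $n$.
\item A basic algebra of $k\otimes_\cO B$ has a presentation by a quiver and relations in which all coefficients lie in $\FF_{\ell^n}$.
\end{enumerate}
\end{thm}

Two recent preprints \cite{O1,O2} announce Donovan's conjecture over $k$ and over $\cO$, and hence Conjecture~\ref{conj:rat}. Finiteness for each $D$ gives a bound depending on $\ell$ and $|D|$. It does not give Theorem~\ref{thm:mf}, in which a single integer serves for all primes and for defect groups of unbounded order. For example, $n(2)$ covers all blocks with metacyclic defect groups. We do not use these preprints. We have compared our results only with their stated conclusions, so some intermediate steps may overlap.

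The proof in \cite{FK} rests on the equivalences of Bonnaf\'e, Dat and Rouquier \cite{BR,BDR}. To leave the class of quasi-simple groups, one has to make these equivalences compatible with all automorphisms at once, including non-cyclic $\ell$-groups of outer automorphisms. We do this in Section~\ref{sec:BDR}. The outcome applies to any question which is invariant under basic Morita equivalence.

\begin{thm}\label{thm:isolated}
There is a finite set $\cS$ of simple groups, independent of $\ell$, with the following property. Every block algebra is basic Morita equivalent to a block algebra $\cO Gb$ such that, for each component $K$ of $G$ of Lie type in characteristic $p\neq\ell$ with $K/Z(K)\notin\cS$, the blocks of $K$ lying under $b$ are isolated.
\end{thm}

The closest earlier result that we know is due to Ruhstorfer \cite{Ru}, who lifted the Bonnaf\'e--Rouquier equivalence to certain extensions by diagonal, field and graph automorphisms. From there we take the idea, which goes back to Digne \cite{Di}, of making field automorphisms algebraic by restriction of scalars. We add two points. First, every $\ell$-group of automorphisms which preserves the relevant Levi subgroup and Lusztig series also preserves a parabolic subgroup (Lemma~\ref{lem:parabolic}). Second, the resulting actions on cohomology glue to an action of the whole stabiliser, up to scalars (Proposition~\ref{prop:glue}).

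Section~\ref{sec:prelims} contains the Clifford theory that we need. In Section~\ref{sec:galois} we show that characters in isolated blocks are close to being rational. After proving the equivariant equivalence in Section~\ref{sec:BDR}, we describe a smallest member of a basic Morita equivalence class in Section~\ref{sec:minimal}. Section~\ref{sec:proof} completes the proofs, and shows that $n(r)$ in Theorem~\ref{thm:main} cannot be replaced by a function of polynomial growth.

\section{Preliminaries}\label{sec:prelims}

\subsection{Blocks and basic Morita equivalences}
A block is a primitive central idempotent. The Frobenius automorphism of $\cO$ acts on the coefficients of $\cO G$, and we denote it by $\sigma$ too. The \emph{Morita Frobenius number} of $\cO Gb$ is the least $m\geq 1$ for which $\cO Gb$ and $\cO G\sigma^m(b)$ are Morita equivalent, and similarly over $k$. The \emph{strong Frobenius number} is the least $m\geq1$ for which some $\cO$-algebra isomorphism between them induces $\chi\mapsto{}^{\sigma^m}\chi$ on characters. Both are Morita invariants \cite[Proposition 2.5]{FK}.

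We write $\mu$ for the group of roots of unity of $\ell'$-order, viewed both in $\cO$ and in $\QQ^{\mathrm{ab}}$, and $\mu_m$ for its subgroup of order $m$. For a finite group $G$ we put
\[ \|G\|=|G:O_{\ell'}(Z(G))| . \]

A Morita equivalence between block algebras is \emph{basic} if it is given by a bimodule with endopermutation source. Such equivalences are closed under composition, and they preserve defect groups, fusion systems and K\"ulshammer--Puig classes \cite[\S7]{Pu}. Recall that endopermutation sources have rank prime to $\ell$. If $X$ is a lattice such that $\End_\cO(X)$ is an $\ell$-permutation module, then the indecomposable summands of $X$ have endopermutation sources.

The first lemma is a variant of a construction of Marcus \cite{Ma}.

\begin{lem}\label{lem:induce}
Let $G=NH$ with $N\unlhd G$. Let $\hat H$ be a central extension of $H$ by a finite $\ell'$-group and let $\hat H_0$ be the preimage of $H\cap N$. Let $X$ be an $\cO[N\rtimes\hat H]$-module whose indecomposable summands have endopermutation sources, and which is a progenerator of $\cO Ne$ for a central idempotent $e$ of $\cO N$. Let $\hat H$ act on the right of $\cO G\otimes_{\cO N}X$ by
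\[ (g\otimes x)h=gh\otimes h^{-1}x . \]
Suppose that the resulting map $\cO\hat H_0\to\End_{\cO N}(X)^\op$ is onto, with kernel generated by a central idempotent $1-e'$. Then each block algebra of $\cO Ge$ is basic Morita equivalent to a block algebra of $\cO\hat He'$.
\end{lem}

\begin{proof}
Both $e$ and $e'$ are $\hat H$-stable, and $\cO G\otimes_{\cO N}X$ is a progenerator of $\cO Ge$. Its opposite endomorphism algebra is $G/N$-graded. The map to this algebra from the crossed product $\cO\hat He'$ is graded and is bijective on identity components, so it is bijective. The bimodule is induced from $X$ along the embedding $N\rtimes\hat H\to G\times\hat H$, $(n,h)\mapsto(nh,h)$. So its summands have endopermutation sources.
\end{proof}

\subsection{Inner automorphisms of blocks}
In this subsection $N\unlhd G$ and $u$ is a $G$-stable block of $\cO N$. The next two lemmas belong to Dade's theory of block extensions \cite{Da}. If $N\leq M\leq G$, we say that a block $v$ of $\cO M$ \emph{extends} $u$ if it covers $u$ and $\cO Mv=\cO Nv$.

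\begin{lem}\label{lem:inner}
Let $N\leq M\unlhd G$. Suppose that $M/N$ is an $\ell'$-group and that $M$ acts on $\cO Nu$ by inner automorphisms.
\begin{enumerate}[\rm(i)]
\item A block $v$ of $\cO M$ covering $u$ extends $u$ if and only if its characters remain irreducible on $N$. Restriction is then a bijection $\Irr(v)\to\Irr(u)$. If such blocks exist, $\Hom(M/N,\mu)$ permutes them regularly.
\item Suppose that a block $b$ of $\cO G$ covers a $G$-stable block $v$ of $\cO M$ which covers $u$ but does not extend it. Then $\cO Gb$ is basic Morita equivalent to a block algebra of smaller $\cO$-rank of a group $\hat G$ with $\|\hat G\|\leq\|G\|$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $A=\cO Nu$. The homogeneous units of the $M/N$-graded algebra $\cO Mu$ which centralise $A$ form a central extension of $M/N$ by $\mu\times(1+J(Z(A)))$. The second factor is uniquely divisible by $|M/N|$. Hence the units of finite $\ell'$-order in this group form a $G$-stable subgroup, which is an extension of $M/N$ by $\mu$. Its span $C$ is a twisted group algebra of $M/N$, and $\cO Mu=A\otimes_\cO C$. The blocks $v$ covering $u$ are the blocks of $C$, and $Cv=\End_\cO(V)$ with $V$ of rank prime to $\ell$. Such a block extends $u$ exactly when $V$ has rank $1$. This gives (i).

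For (ii), let $\hat G$ be the group of pairs $(g,s)\in G\times\mathrm{SL}(V)$ such that $g$ and $s$ induce the same automorphism of $Cv$. It is a central extension of $G$ by an $\ell'$-group, it contains $N=N\times1$ as a normal subgroup, and the preimage of $Z(G)$ is central. We have $\cO Gv=\End_\cO(V)\otimes A'$, where $A'$ is the centraliser of $Cv$. Here $A'$ is a crossed product of $A$ with $G/M$, and $(g,s)\mapsto s^{-1}gv$ defines a graded homomorphism $\cO\hat G\to A'$.

Let $\hat M$ be the preimage of $M$ and write $\cO\hat Mu=A\otimes\hat C$ as above. Our homomorphism is the identity on $A$ and sends $\hat C$ to $\cO$. On $\cO\hat M$ it is therefore the projection onto a $\hat G$-stable block $\hat v$ extending $u$. It follows that $\cO\hat G\hat v\cong A'$, so $\cO Gv\cong\End_\cO(V)\otimes\cO\hat G\hat v$.

The corresponding bimodule is a summand of the module induced from $V$ along the diagonal map $\hat G\to G\times\hat G$. The $G$-module $C$ is monomial with coefficients in $\mu$, so its summand $\End_\cO(V)$ is an $\ell$-permutation module. Thus the equivalence is basic.
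\end{proof}

Let $(Q,f)$ be a maximal $u$-Brauer pair, and put $\Gamma=N_G(Q,f)$ and $C=C_N(Q)$. Then $G=N\Gamma$, and $E=(\Gamma\cap N)/QC$ is an $\ell'$-group acting faithfully on $Q/\Phi(Q)$. Let $V_f$ be the unique simple $kQCf$-module. The quotient of $k\Gamma f$ by the ideal generated by $J(kQCf)$ has the form $\End_k(V_f)\otimes\mathcal T$, where $\mathcal T$ is a twisted group algebra of $\Gamma/QC$. Let $\tilde E$ be the group of homogeneous units of $\mathcal T$ with degree in $E$. It is a central extension of $E$ by $k^\times$, on which $\Gamma$ acts.

\begin{lem}\label{lem:localinner}
If $x\in\Gamma$ acts trivially on $Q$ and on $\tilde E$, then $x$ acts on $\cO Nu$ as an inner automorphism.
\end{lem}

\begin{proof}
We must show that the $\cO[N\times N]$-modules $\cO Nu$ and $\cO Nux$ are isomorphic. Both are indecomposable $\ell$-permutation modules with vertex $\Delta Q$. By \cite{Br} it suffices to compare their Brauer quotients at $\Delta Q$. These are induced from the modules $kCf$ and $kCfx$ for $(C\times C)\Delta(\Gamma\cap N)/\Delta Q$, which are indecomposable and projective. Their simple quotients are $\End_k(V_f)\otimes1$ and $\End_k(V_f)\otimes\tilde x$, where $\tilde x\in\mathcal T$ is a unit of the degree of $x$. As $\tilde x$ centralises $\tilde E$, multiplication by $\tilde x$ is an isomorphism between these quotients.
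\end{proof}

Let $t$ be a prime. Consider a series of normal subgroups of a finite $t$-group, running from $1$ to the whole group, with abelian factors of exponents $e_1,\dots,e_m$. We call it an \emph{abelian series} of \emph{weight} $\prod_i\bigl(\gcd(2,t)e_i\bigr)$.

\begin{lem}\label{lem:weight}
Let $N\leq M\unlhd G$ and let $\cV$ be an $\FF_\ell G$-module. Suppose that $M$ contains every $\ell'$-element of $G$ which acts trivially on $\cV$ and as an inner automorphism on $\cO Nu$. Let $R\geq\dim\cV+\dim Q/\Phi(Q)$ and $\Lambda=\Lambda(R)$. Then for each prime $t\neq\ell$, a Sylow $t$-subgroup of $G/M$ has an abelian series of weight dividing $4\Lambda^3(\ell^\Lambda-1)$.
\end{lem}

\begin{proof}
Put $e=\ell^\Lambda-1$. Every $\ell'$-element of $\mathrm{GL}_R(\ell)$ has order dividing $e$. Let $S$ be a Sylow $t$-subgroup of $\Gamma$. It maps onto a Sylow $t$-subgroup of $G/M$. Its representation on $\cV'=\cV\oplus Q/\Phi(Q)$ becomes monomial over $k$. Hence there is $A\unlhd S$ such that $S/A$ embeds in the symmetric group of degree $R$ and $A_1=[A,A]A^e$ acts trivially on $\cV'$. The group $S/A$ has a series of normal subgroups with $\lfloor\log_tR\rfloor$ elementary abelian factors. Its exponent divides $\Lambda$, and the weight of this series divides $\Lambda^2$. So it is enough to show that $A_1M/M$ is abelian of exponent dividing $\Lambda$.

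By coprime action $A_1$ centralises $Q$, and therefore $E$. It acts on $\tilde E$ through a homomorphism $A_1\to\Hom(E,k^\times)$, $x\mapsto\lambda_x$. The kernel lies in $M$ by Lemma~\ref{lem:localinner}.

Let $E_A$ be the image of $A\cap N$ in $E$. As $E$ is faithful on $Q/\Phi(Q)$, the group $A$ centralises $E_A$, and $E_A$ has exponent dividing $e$. So $A$ acts on the preimage of $E_A$ in $\tilde E$ through $\Hom(E_A,k^\times)$, which is abelian of exponent dividing $e$. Thus $\lambda_x$ is trivial on $E_A$ for $x\in A_1$. Now $S\cap N$ maps onto a Sylow $t$-subgroup of $E$, and its $\Lambda$-th powers lie in $A\cap N$. Since $\lambda_x$ has $t$-power order, $\lambda_x^\Lambda=1$.
\end{proof}

\subsection{Central extensions}

\begin{lem}\label{lem:cover}
Let $X$ be a finite group and $w$ an integer prime to $\ell$. Suppose that for each $t\neq\ell$ a Sylow $t$-subgroup of $X$ has an abelian series of weight dividing $w$. Then every central extension $\hat X$ of $X$ by $\mu$ has a finite subgroup which maps onto $X$ and whose $\ell'$-elements have order dividing $w$.
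\end{lem}

\begin{proof}
Let $T$ be a Sylow $t$-subgroup, with preimage $\hat T$. Let $A$ be the lowest term of the series, of exponent $e$, and put $e'=\gcd(2,t)e$. Commutators in the preimage $\hat A$ of $A$ are central of order dividing $e$. So $a\mapsto a^{e'}$ is a homomorphism $\hat A\to\mu$. Its kernel is normal in $\hat T$ and maps onto $A$. The quotient of $\hat T$ by this kernel is a central extension of $T/A$ by $\mu/\mu_{e'}\cong\mu$. By induction, $\hat T$ has a subgroup which maps onto $T$ and has exponent dividing the $t$-part $w_t$ of $w$. We may enlarge it so that it meets $\mu$ in $\mu_{w_t}$.

Let $\xi_t\in H^2(T,\mu_{w_t})$ be the class of this subgroup. A central extension of a cyclic group of order dividing $m$ by $\mu_m$ has exponent dividing $m$ if and only if it splits. Hence $\xi_t$ is trivial on all cyclic subgroups. By the Mackey formula, so is
\[ \xi=\sum_{t\neq\ell}|X:T|^{-1}\mathrm{cor}_T^X(\xi_t)\in H^2(X,\mu_w). \]
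The image of $\xi$ in $H^2(X,\mu)$ is the class of $\hat X$. So the extension defined by $\xi$ embeds in $\hat X$ and has the required property.
\end{proof}

\subsection{Galois cocycles}
Let $\cG$ be the group of automorphisms of $\QQ^{\mathrm{ab}}$ fixing all roots of unity of $\ell$-power order. Thus $\cG=\Aut(\mu)=\prod_{t\neq\ell}\ZZ_t^\times$, and $\sigma\in\cG$. Through its action on characters, $\cG$ permutes the blocks of any finite group. Write $\cG^a$ for the subgroup of $a$-th powers, and $y(a)$ for the number of its fixed points in $\mu$. Then $y(a)$ divides a number which depends on $a$ but not on $\ell$, namely the largest $m$ such that $(\ZZ/m)^\times$ has exponent dividing $a$.

The next lemma, a form of Sah's lemma, is the reason for working with $\cG$ and not only with $\sigma$.

\begin{lem}\label{lem:sah}
Let $\Xi$ be a finite group of linear characters with values in $\mu$, and let $\gamma\mapsto\lambda_\gamma$ be a $1$-cocycle $\cG^a\to\Xi$. There is $\eta\in\Xi$ such that $\lambda_\gamma^{y(a)}={}^\gamma\eta/\eta$ for all $\gamma\in\cG^a$. In particular $\lambda_\gamma^{y(a)}=1$ if $\gamma$ acts trivially on $\Xi$.
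\end{lem}

\begin{proof}
Choosing its components one prime at a time, we find $\delta\in\cG^a$ such that $\delta-1=y(a)\varepsilon$ with $\varepsilon\in\prod_{t\neq\ell}\ZZ_t^\times$. From $\lambda_{\gamma\delta}=\lambda_{\delta\gamma}$ we get $\lambda_\gamma^{\delta-1}={}^\gamma\lambda_\delta/\lambda_\delta$. Take $\eta=\lambda_\delta^{1/\varepsilon}$.
\end{proof}

\section{Galois actions and isolated blocks}\label{sec:galois}

In this section and the next, algebraic groups are over $\overline\FF_p$ with $p\neq\ell$, and $F$ is a Steinberg endomorphism. For $\bG$ connected reductive and a semisimple $\ell'$-element $s\in\bG^{*F}$, the set $\cE_\ell(\bG^F,s)$ is a union of blocks \cite[Theorem 9.12]{CE}. We denote the sum of these blocks by $e_s^{\bG^F}$. They are called \emph{isolated} if $C^\circ_{\bG^*}(s)$ lies in no proper Levi subgroup of $\bG^*$. If $\bG$ is simple and simply connected, such an $s$ has order at most $6$ (see \cite[Section 5]{FK}), so $s^{60}=1$.

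\subsection{Characters}

\begin{prop}\label{prop:lie}
There is an absolute constant $c_1$, divisible by $4$, with the following property. If $\bK$ is simple and simply connected and $s^{60}=1$, then $\cG^{c_1}$ fixes every character in $\cE_\ell(\bK^F,s)$.
\end{prop}

\begin{proof}
Let $\gamma\in\cG^4$, so that $\gamma$ fixes the $60$-th roots of unity. A character $\psi\in\cE_\ell(\bK^F,s)$ is a constituent of some $R_\bT^\bK(\theta)$ such that the $\ell'$-part of $\theta$ has order dividing $60$. Then $\gamma$ fixes $\theta$, and by the character formula it fixes $R_\bT^\bK(\theta)$. The number of constituents of this virtual character is at most the order of the Weyl group. This settles the groups of rank at most $8$.

So let $\bK$ be classical of larger rank, and let $\bK\to\widetilde\bK$ be a regular embedding. Let $\psi\in\cE(\bK^F,x)$ and lift $x$ to $\tilde x\in\widetilde\bK^{*F}$. On roots of unity of order dividing $|\widetilde\bK^F|$, the automorphism $\gamma$ is the $a$-th power map for some integer $a$, and $x^a=x$. Thus $\tilde x^{a-1}$ lies in the kernel of $\widetilde\bK^*\to\bK^*$ and corresponds to a linear character of $\widetilde\bK^F/\bK^F$. The automorphism $\gamma$ multiplies each torus character in the series of $\tilde x$ by this linear character. By \cite[Lemma 3.8]{FK}, ${}^\gamma\psi$ is conjugate to $\psi$ under $\widetilde\bK^F$. Outside type $A$, the group of outer diagonal automorphisms has order dividing $4$, so $\gamma^4$ fixes $\psi$.

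In type $A$ we follow the method of \cite{ST}. Take $\widetilde\bK^F$ to be a general linear or unitary group, and let $\tilde\psi\in\Irr(\widetilde\bK^F)$ lie over $\psi$. By \cite[\S3.2]{Ka}, $\tilde\psi$ has multiplicity one in some generalised Gelfand--Graev character. That character is induced from a character $\Theta$ of $\bK^F$ supported on unipotent elements. So exactly one $\widetilde\bK^F$-conjugate of $\psi$ occurs in $\Theta$. In a special linear or unitary group, every unipotent element $v$ is conjugate to $v^{a^2}$ for $a$ prime to $p$ \cite{TZ}. Hence $\gamma^2$ fixes $\Theta$. It therefore fixes one conjugate of $\psi$, and so all of them.
\end{proof}

\begin{lem}\label{lem:brauer}
Let $\bC$ be connected reductive and let $s\in\bC^{*F}$ be a semisimple $\ell'$-element with $s^{60}=1$. Then $\sigma^{60c_1}$ fixes every irreducible Brauer character $\varphi$ belonging to $e_s^{\bC^F}$.
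\end{lem}

\begin{proof}
Let $\bC_{\mathrm{sc}}$ be the simply connected cover of $[\bC,\bC]$. Then $\bC_{\mathrm{sc}}^F$ is a direct product of groups as in Proposition~\ref{prop:lie}. Its image in $\bC^F$ is normal, and the quotient is abelian, with characters $\hat z$ for $z\in Z(\bC^*)^F$. The constituents of $\varphi$ on $\bC_{\mathrm{sc}}^F$ lie in the series of the image of $s$, so $\tau=\sigma^{c_1}$ fixes them. Hence ${}^\tau\varphi=\hat z\varphi$ for an $\ell'$-element $z$. Since $\tau$ fixes $e_s^{\bC^F}$, the elements $s$ and $sz$ are conjugate. Thus $z^{60}=1$, so $\tau$ fixes $\hat z$ and $\tau^{60}$ fixes $\varphi$.
\end{proof}

\subsection{Automorphisms}
Fix a finite set $\cS$ of simple groups, independent of $\ell$, such that every non-abelian simple group outside $\cS$ either is alternating of degree at least $9$, or has universal cover $\bK^{F_1}$, where $\bK$ is simple and simply connected in a uniquely determined characteristic and $F_1$ is a Steinberg endomorphism. The following lemma is a version of restriction of scalars, compare \cite{Di,Ru}.

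\begin{lem}\label{lem:model}
Let $K=\bK^{F_1}$ be such a universal cover and let $m\geq1$. There are a direct power $\bG$ of $\bK$, a Steinberg endomorphism $F$ of $\bG$, and an isomorphism $\bG^F\cong K^m$ such that the action of $\Aut(\bG^F)$ extends to an action on $\bG$ by automorphisms of algebraic groups commuting with $F$. The subgroup $(\bG/Z(\bG))^F$ acts by conjugation.
\end{lem}

\begin{proof}
Since $\Aut(K^m)=\Aut(K)\wr\mathfrak S_m$, we may take $m=1$. Let $A$ be the centraliser of $F_1$ in the group generated by the bijective endomorphisms of $\bK$. Then $\Aut(K)=A/\langle F_1\rangle$ by \cite[Theorem 2.5.4]{GLS}. Let $A_0\leq A$ consist of the automorphisms of $\bK$ as an algebraic group. By \cite[\S1.15]{GLS} we have $A=A_0\rtimes\langle F_0\rangle$ for an endomorphism $F_0$, and $F_1\in F_0^jA_0$ for some $j\geq1$. Put
\[ \bG=\{f\colon A\to\bK\mid f(ax)=a(f(x)),\ f(F_1x)=f(x)\text{ for }a\in A_0,\ x\in A\}. \]
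Then $\bG\cong\bK^j$, and $A/\langle F_1\rangle$ acts algebraically on $\bG$ by right translation. This action commutes with the endomorphism given by $F(f)(x)=F_0(f(F_0^{-1}x))$. We have $F^j(f)=F_1\circ f$, so $F$ is a Steinberg endomorphism. Its fixed points are the functions $x\mapsto x(g)$ with $g\in K$. So $f\mapsto f(1)$ is an equivariant isomorphism $\bG^F\to K$. An element $g\in(\bK/Z(\bK))^{F_1}$ acts as conjugation by the function $x\mapsto x(g)$.
\end{proof}

As usual for restriction of scalars, this isomorphism respects Lusztig series, the orders of their labels, and the property of being isolated.

We shall also need the following form of \cite[Theorem 4.14]{BDR}. Let $Q$ be a finite $\ell$-group of automorphisms of a connected reductive group $\bG$, commuting with $F$ and fixing $e_s^{\bG^F}$. Then $\Br_Q(e_s^{\bG^F})$ is the reduction modulo $\ell$ of a sum of idempotents $e_{s'}^{\bC^F}$, where $\bC=C^\circ_\bG(Q)$. The torus characters in the series of $s'$ are restrictions of torus characters in the series of $s$. In particular, the order of $s'$ divides that of $s$.

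\begin{defi}
A block $u$ of a quasi-simple group $K$ is \emph{admissible} if $K/Z(K)$ is alternating or lies in $\cS$, or if $K$ is a quotient of a group $\bK^{F_1}$ as above, in characteristic $p\neq\ell$, and $u$ is dominated by an isolated block.
\end{defi}

\begin{prop}\label{prop:admissible}
There is an absolute constant $c_2$ with the following properties. Let $\psi$ be an irreducible character in an admissible block of $K$.
\begin{enumerate}[\rm(i)]
\item The group $\cG^{c_2}$ fixes $\psi$.
\item If a cyclic $\ell$-group $\langle h\rangle$ acts on $K$, then $\sigma^{c_2}$ fixes every extension $\theta$ of $\psi$ to $K\rtimes\langle h\rangle$.
\end{enumerate}
\end{prop}

\begin{proof}
By the formulas of Frobenius and Schur, the character values of alternating groups and of their double covers lie in composites of quadratic fields. Together with the finiteness of $\cS$ and Proposition~\ref{prop:lie}, this gives (i).

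For (ii), first let $K/Z(K)$ be alternating or in $\cS$, so that $m=|\mathrm{Out}(K)|$ is bounded. Let $\tau$ be a power of $\sigma$ fixing $\psi$, and write ${}^\tau\theta=\lambda\theta$ with $\lambda\in\Irr(\langle h\rangle)$. The group $K\langle h^m\rangle$ is the product of $K$ and a central $\ell$-subgroup, so $\tau$ fixes the restriction of $\theta$ to it. Hence $\lambda^m=1$, and $\tau^m$ fixes $\theta$.

In the remaining case we may assume that $K=\bG^F$ as in Lemma~\ref{lem:model}, with $\psi\in\cE_\ell(\bG^F,s)$ and $s^{60}=1$. Let $x$ be an $\ell$-element of $K\rtimes\langle h\rangle$. Then $\bC=C_\bG(x)$ is connected reductive, by Steinberg's theorem. By Brauer's second main theorem, the function $g\mapsto\theta(xg)$ on $\ell'$-elements of $\bC^F$ is a combination of Brauer characters belonging to $\Br_{\langle x\rangle}(e_s^{\bG^F})$. Its coefficients are sums of roots of unity of $\ell$-power order. The result quoted above and Lemma~\ref{lem:brauer} show that $\sigma^{60c_1}$ fixes $\theta(xg)$.
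\end{proof}

\section{An equivariant Bonnaf\'e--Dat--Rouquier theorem}\label{sec:BDR}

Let $\bG$ be connected reductive and let $\bL$ be an $F$-stable Levi subgroup. Let $s\in\bL^{*F}$ be a semisimple $\ell'$-element with $C^\circ_{\bG^*}(s)\leq\bL^*$, and put $e=e_s^{\bL^F}$. For a parabolic subgroup $\bL\bU$ with unipotent radical $\bU$, put
\[ \bY_\bU=\{g\bU\mid g^{-1}F(g)\in\bU F(\bU)\},\qquad X_\bU=H_c^{\dim\bY_\bU}(\bY_\bU,\cO)e . \]
Let $\cP$ be a finite group of automorphisms of the algebraic group $\bG$ which commute with $F$ and stabilise $\bL$, $e$ and $\bU$. Then $(\bG^F\times\bL^F)\rtimes\cP$ acts on $\bY_\bU$. The cohomology is computed by a bounded complex $G\Gamma_c(\bY_\bU,\cO)$ of $\ell$-permutation modules for this group \cite{Ri}.

\begin{thm}[\cite{BR,BDR}]\label{thm:BDR}
In this situation the following hold.
\begin{enumerate}[\rm(i)]
\item The module $X_\bU$ is $\cO$-free and is the only non-zero cohomology group of $G\Gamma_c(\bY_\bU,\cO)e$. If $C_{\bG^*}(s)\leq\bL^*$, it induces a Morita equivalence between $\cO\bG^Fe_s^{\bG^F}$ and $\cO\bL^Fe$.
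\item If $\bL\bU'$ is another $\cP$-stable parabolic subgroup, there is an isomorphism of bimodules $X_\bU\cong X_{\bU'}$ commuting with $\cP$.
\item The Brauer quotient of $G\Gamma_c(\bY_\bU,\cO)e$ at any $\ell$-subgroup of $(\bG^F\times\bL^F)\rtimes\cP$ has cohomology in at most one degree.
\end{enumerate}
\end{thm}

Part (i) is in \cite[\S11]{BR}. Part (ii) is \cite[Theorem 7.2]{BDR}. The isomorphism there is composed of maps induced by morphisms between varieties constructed from $\bU$, $\bU'$ and $F$, and these morphisms commute with $\cP$. Part (iii) combines three results of \cite[Sections 3 and 4]{BDR}, applied to the reductive group $\bG\rtimes\cP$. An $\ell$-subgroup with fixed points on $\bY_\bU$ is conjugate to a diagonal subgroup $\Delta Q$ with $Q\leq\bL^F\rtimes\cP$. The fixed points of $\Delta Q$ form the Deligne--Lusztig variety of $C_\bU(Q)$ in $C_\bG(Q)$. Each series occurring in $\Br_Q(e)$ again satisfies our hypothesis on connected centralisers, for $C^\circ_\bL(Q)$ in $C^\circ_\bG(Q)$, so that (i) applies to it. The cited statements are made over sufficiently large coefficient rings. They descend to unramified ones by flatness and the Noether--Deuring theorem, as in \cite[Proposition 4.2]{FK}.

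From now on $(\bG,F)$ is as in Lemma~\ref{lem:model}, and $\bL^*$ is the smallest Levi subgroup containing $C^\circ_{\bG^*}(s)$. The pair $(\bL,e)$ is determined by $e_s^{\bG^F}$ up to $\bG^F$-conjugacy. Indeed, take any pair $(\bT,\theta)$ in the series of $s$. Up to conjugacy, $\bL$ is the Levi subgroup containing $\bT$ whose coroots are those in the span of the coroots orthogonal to $\theta$, and $e$ is the idempotent of the series of $(\bT,\theta)$ in $\bL$. This description is preserved by $\Aut(\bG^F)$. Put
\[ I=(\bL/Z(\bG))^F\leq\Aut(\bG^F). \]
This group stabilises $e$ and every $\bU$.

\begin{lem}\label{lem:parabolic}
Let $I\leq\cP\leq\Aut(\bG^F)$. Suppose that $\cP$ stabilises $\bL$ and $e$, and that $\cP/I$ is an $\ell$-group. Then $\cP$ stabilises a parabolic subgroup with Levi complement $\bL$.
\end{lem}

\begin{proof}
Let $(\bT,\theta)$ be a pair of $\bL$ in the series of $s$ and put $V=X(\bT)\otimes\mathbb R$. The character $\theta$ defines a point of $V/X(\bT)$ of finite order prime to $\ell$. Let $x\in V$ be a lift of it. The coroots taking integer values at $x$ span the same space as the coroots of $\bL$. Their common kernel is $V^\bL=\Hom(\bL,\mathbb G_m)\otimes\mathbb R$, on which $\cP/I$ acts. It suffices to find a $\cP$-fixed vector in $V^\bL$ on which only the coroots of $\bL$ vanish. So let $\Psi$ be the set of coroots vanishing on all $\cP$-fixed vectors of $V^\bL$. We show that $\Psi$ is the coroot system of $\bL$.

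For $a\in\cP$, the pairs $(\bT,\theta)$ and $a(\bT,\theta)$ are geometrically conjugate in $\bL$. Compose $a$ with a suitable inner automorphism of $\bL$, and then with a translation by an element of $X(\bT)$. This gives an affine automorphism of $V$ which fixes $x$ and permutes the hyperplanes $\{v\mid\langle v,\alpha^\vee\rangle=j\}$, $j\in\ZZ$. Its linear part acts on $V^\bL$ as $a$ does, and so preserves $\Psi$.

Write $V=\ker\Psi\oplus\bigoplus_iV_i$ according to the irreducible components $\Psi_i$ of $\Psi$. Suppose that $\Psi_1$ contains a coroot which is not a coroot of $\bL$. Then $V'=V_1\cap V^\bL$ is non-zero. The stabiliser $\cP_1$ of $V'$ in $\cP$ fixes no non-zero vector of $V'$, since the sum of the $\cP$-orbit of such a vector would be fixed and would not lie in $\ker\Psi$.

Let $x_1$ be the component of $x$ in $V_1$. Its facet for the affine arrangement of $\Psi_1$ is an open simplex in $x_1+V'$. The $\ell$-group $\cP_1/I$ acts on the closure of this simplex, with $x_1$ as its only fixed point. The barycentre of each orbit of vertices is fixed. So there is just one orbit, of size $\ell^j>1$, and $x_1$ is its barycentre. Some affine simple root vanishes at all the vertices but one, where it has value $1/m$ for a positive integer $m$. Its value at $x_1$ is $1/(m\ell^j)$. This is impossible, since the values of coroots at $x$ have denominators prime to $\ell$.
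\end{proof}

Fix $\bU$ and put $X=X_\bU$. It is a module for $\bG^F\rtimes I$. This structure determines the right action of $\bL^F$, because the image in $I$ of $l\in\bL^F$ acts as $x\mapsto lxl^{-1}$. Let $a\in\Aut(\bG^F)$ stabilise $(\bL,e)$. We call an $\cO$-linear automorphism $\phi$ of $X$ \emph{$a$-twisted} if $\phi\circ g=a(g)\circ\phi$ for all $g\in\bG^F\rtimes I$. Such maps exist: compose the map $X_\bU\to X_{a(\bU)}$ induced by $a$ with the isomorphism of Theorem~\ref{thm:BDR}(ii) for $\cP=I$.

Put $W=N_{\bG^F}(\bL,e)/\bL^F$. For each $n$ in a set of representatives of $W$, choose an $n$-twisted map $\phi_n$. Define a $\bG^F$-automorphism $w_n$ of $X$ by $w_n(x)=n\phi_n^{-1}(x)$.

\begin{lem}\label{lem:end}
The module $X$ is a progenerator of $\cO\bG^Fe_s^{\bG^F}$, and $\cO\bL^Fe$ acts faithfully on it. Moreover
\[ \End_{\bG^F}(X)^\op=\bigoplus_{n\in W}\cO\bL^Fe\,w_n,\qquad \End_{\bG^F\rtimes I}(X)=(\cO\bL^Fe)^I . \]
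\end{lem}

\begin{proof}
As in \cite[Section 7]{BDR} we use a regular embedding $\bG\to\widetilde\bG$. Put $\widetilde\bL=\bL Z(\widetilde\bG)$, so that $\widetilde\bL^F$ maps onto $I$. The module $\widetilde X=\cO\widetilde\bG^F\otimes_{\cO\bG^F}X$ has a right action of $\widetilde\bL^F$ by $(g\otimes x)l=gl\otimes\bar l^{-1}x$, where $\bar l$ is the image of $l$ in $I$. It is the middle cohomology of the variety $\bY_\bU$ for $\widetilde\bG$, multiplied by $e$.

We have $e=\sum_{\tilde s}e_{\tilde s}$, where $\tilde s$ runs over the $\widetilde\bL^{*F}$-classes containing an $\ell'$-element lifting $s$, and $e_{\tilde s}$ is the corresponding idempotent of $\cO\widetilde\bL^F$. Each $C_{\widetilde\bG^*}(\tilde s)$ is connected, so it lies in $\widetilde\bL^*$. This has two consequences. Each $\widetilde Xe_{\tilde s}$ induces a Morita equivalence, and $W$ permutes the $e_{\tilde s}$ freely. An element of $\widetilde\bG^{*F}$ which conjugates one lift of $s$ to another centralises $s$, and hence normalises $\widetilde\bL^*$. Thus two summands $\widetilde Xe_{\tilde s}$ belong to the same series of $\widetilde\bG^F$ exactly when their idempotents are in the same $W$-orbit.

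The automorphism $\tilde w_n=1\otimes w_n$ satisfies $\tilde w_n(xl)=\tilde w_n(x)\,n^{-1}ln$ for $l\in\widetilde\bL^F$. It therefore maps $\widetilde Xe_{\tilde s}$ onto $\widetilde Xe_{\tilde s}^n$. It follows that
\[ \End_{\widetilde\bG^F}(\widetilde X)^\op=\bigoplus_{n\in W}\cO\widetilde\bL^Fe\,\tilde w_n , \]
and that the centraliser of $\widetilde\bL^F$ in this algebra is $Z(\cO\widetilde\bL^Fe)$. Taking identity components for the grading by $\widetilde\bG^F/\bG^F$ gives both formulas. Finally, $\widetilde X$ is a progenerator of $\cO\widetilde\bG^Fe_s^{\bG^F}$, and its restriction to $\bG^F$ is a sum of copies of $X$.
\end{proof}

Let $d$ be a primitive idempotent of the commutative ring $(\cO\bL^Fe)^I$, and let $\cA$ be the stabiliser of $(\bL,d)$ in $\Aut(\bG^F)$. It stabilises $e$ and contains $I$ as a normal subgroup.

\begin{prop}\label{prop:glue}
There is a central extension $\hat\cA$ of $\cA$ by a finite subgroup $Y$ of $\mu$, in which $I$ lifts to a normal subgroup, with the following properties. The action of $\bG^F\rtimes I$ on $Xd$ extends to $\bG^F\rtimes\hat\cA$, with $Y$ acting by scalar multiplication, and $\End_\cO(Xd)$ is an $\ell$-permutation module for this group.
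\end{prop}

\begin{proof}
Let $R=(\cO\bL^Fd)^I$. This ring is local, so $R^\times=\mu\times R_1$, where $R_1=1+J(R)$ is uniquely divisible by all integers prime to $\ell$. Let $\mathfrak E$ be the group of pairs $(a,\phi)$ with $a\in\cA$ and $\phi$ an $a$-twisted automorphism of $Xd$. By Lemma~\ref{lem:end} it is an extension of $\cA$ by $R^\times$. The given action embeds $I$ in $\mathfrak E$ as a normal subgroup. So we have an extension
\begin{equation}\label{eq:ext}
1\to R_1\to\mathfrak E/I\mu\to\cA/I\to1 .
\end{equation}

Let $\cP/I$ be an $\ell$-subgroup of $\cA/I$. Choose a $\cP$-stable $\bU'$ by Lemma~\ref{lem:parabolic}, and an isomorphism $X_{\bU'}d\cong Xd$ of $\bG^F\rtimes I$-modules. Transporting the action of $\cP$ gives a splitting of \eqref{eq:ext} over $\cP/I$. By Theorem~\ref{thm:BDR}(ii), the $R_1$-conjugacy class of this splitting does not depend on the choices. These classes are therefore compatible with restriction to subgroups. By transport of structure they are also compatible with conjugation by $\mathfrak E$.

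Now take $\cP/I$ to be a Sylow $\ell$-subgroup. Restriction to $\cP/I$ identifies $H^i(\cA/I,R_1)$ with the group of stable elements of $H^i(\cP/I,R_1)$. For $i=2$ this shows that \eqref{eq:ext} splits. The difference between the restriction of a splitting and the splitting constructed above is an element of $H^1(\cP/I,R_1)$. It is stable, by the previous paragraph. So we may modify the global splitting to make its restriction to $\cP/I$ conjugate to the one constructed above.

The preimage in $\mathfrak E$ of the image of this splitting is a central extension of $\cA$ by $\mu$. Let $\hat\cA$ be a finite subgroup of it which contains $I$ and maps onto $\cA$.

As a module for $\bG^F\rtimes\cP$, which has $\ell'$-index in $\bG^F\rtimes\cA$, the algebra $\End_\cO(Xd)$ is a summand of $\End_\cO(X_{\bU'})$. Put $C=G\Gamma_c(\bY_{\bU'},\cO)e$. By Theorem~\ref{thm:BDR}(iii), all Brauer quotients of $C\otimes_\cO C^*$ have cohomology only in degree $0$. A map of $\ell$-permutation modules which is surjective on all Brauer quotients is split surjective, and dually for injective maps \cite[\S6]{Bo}. Removing contractible summands from both ends, we see that $C\otimes_\cO C^*$ is homotopy equivalent to an $\ell$-permutation module. That module is its cohomology, $\End_\cO(X_{\bU'})$.
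\end{proof}

\begin{thm}\label{thm:descent}
Let $K$ be a component of a finite group $G$, of Lie type in characteristic $p\neq\ell$, with $K/Z(K)\notin\cS$. Let $N$ be the product of the conjugates of $K$. Suppose that a block $b$ of $\cO G$ covers a $G$-stable block $u$ of $\cO N$, and that the block of $K$ covered by $u$ is not admissible. Then $\cO Gb$ is basic Morita equivalent to a block algebra of a group $\hat H$ with $\|\hat H\|<\|G\|$. The group $\hat H$ is a central extension of a proper subgroup of $G$ by an $\ell'$-group.
\end{thm}

\begin{proof}
Write the universal cover of $N$ as $\bG^F$, using Lemma~\ref{lem:model}, so that $N=\bG^F/Z_0$. Conjugation gives a homomorphism $G\to\Aut(\bG^F)$. Let $\hat u$ be the block of $\bG^F$ dominating $u$. It lies in the series of an element $s$ which is not isolated, so $\bL\neq\bG$. Choose $d$ with $\hat uXd\neq0$, and let $H$ be the stabiliser of $(\bL,d)$ in $G$.

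We claim that $G=NH$. Let $g\in G$. As $g$ fixes $e_s^{\bG^F}$, we may multiply $g$ by an element of $N$ so that it stabilises $(\bL,e)$. Using a $g$-twisted automorphism of $X$ we see that $\hat uXg(d)\neq0$. By Lemma~\ref{lem:end}, the $\bG^F$-modules $Xd$ and $Xd'$ are isomorphic if $d$ and $d'$ are $W$-conjugate, and otherwise there is no non-zero homomorphism between them. Since $X$ is a progenerator, different $W$-orbits give progenerators for disjoint sets of blocks. So $g(d)$ is $W$-conjugate to $d$, and the claim follows.

Next, $H$ is proper. Otherwise $\bK^{F_1}$ normalises a proper $F_1$-stable Levi subgroup of $\bK$. Comparing $p$-parts of orders shows that it is not contained in this Levi subgroup. So $K/Z(K)$ is a section of the Weyl group of $\bK$. The Weyl group has order at most $2^\nu$, where $\nu$ is the number of positive roots. But $|K/Z(K)|$ exceeds the square of the degree of the Steinberg character, and this square is at least $2^\nu$.

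Let $\hat H$ be the fibre product of $H$ and $\hat\cA$ over $\cA$. The centre of $G$ lies in $H$ and maps trivially to $\cA$, so its preimage in $\hat H$ is central. Hence $\|\hat H\|<\|G\|$. We apply Lemma~\ref{lem:induce} to the $\cO[N\rtimes\hat H]$-module $\bar X=\cO\otimes_{\cO Z_0}Xd$. It is a progenerator for a sum of blocks of $\cO N$ which includes $u$.

By Proposition~\ref{prop:glue}, each indecomposable summand of the $\cO[\bG^F\rtimes\hat H]$-module $Xd$ has a vertex $P$ and an endopermutation source $V$. The module $V$ has $\ell'$-rank and is projective on $P\cap\bG^F$, so $P\cap\bG^F=1$. Thus $P$ embeds in $N\rtimes\hat H$, and the $Z_0$-coinvariants of the summand are a summand of the module induced from $V$ along this embedding. So the summands of $\bar X$ have endopermutation sources.

Finally, let $\hat H_1$ be the fibre product of $N_{\bG^F}(\bL,d)$ and $\hat\cA$ over $\cA$. It contains $\bL^F\times Y$, and $\hat H_0=\hat H_1/Z_0$. The formula of Lemma~\ref{lem:induce} gives a right action of $\hat H_1$ on $Xd$. In it $\bL^F$ acts in the usual way, and coset representatives act as maps $w_n$ with $n$ stabilising $d$. Let $e_Y$ be the idempotent of the character by which $Y$ acts. Lemma~\ref{lem:end} gives
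\[ \cO\hat H_1de_Y\cong\End_{\bG^F}(Xd)^\op . \]
Since $Xd$ is projective, $\End_N(\bar X)=\cO\otimes_{\cO Z_0}\End_{\bG^F}(Xd)$. So the last hypothesis of Lemma~\ref{lem:induce} holds, with $e'$ the image of $de_Y$.
\end{proof}

\section{Minimal blocks}\label{sec:minimal}

Let $b$ be a block of $\cO G$. We call $(G,b)$ \emph{minimal} if the pair $(\|G\|,\mathrm{rank}_\cO\,\cO Gb)$ is lexicographically least among all blocks basic Morita equivalent to $\cO Gb$. In this section $(G,b)$ is minimal, $D$ is a defect group of sectional rank at most $r$, and $Z=O_{\ell'}(Z(G))$. The first two parts of the next lemma are the standard reductions, used for instance in \cite{EL,EEL}.

\begin{lem}\label{lem:minimal}
\begin{enumerate}[\rm(i)]
\item Each block of a normal subgroup of $G$ which is covered by $b$ is $G$-stable. In particular, each component has a unique block lying under $b$.
\item The Fitting subgroup of $G$ is $Z\times O_\ell(G)$. The block of each component has non-central defect groups.
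\item Each component whose block is not admissible is a quotient of a group $\bK^{F_1}$ in characteristic $\ell$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) holds by the Fong--Reynolds reduction. Suppose that $Z\leq N\unlhd G$ and that $b$ covers a nilpotent block of $N$, with defect group $Q$. By \cite{KP}, $\cO Gb$ is basic Morita equivalent to a block algebra of a central $\ell'$-extension of a group of order $|G:N||Q|$. Minimality forces $N=Z\times Q$. Apply this to the Fitting subgroup, and to the product of $Z$ with the conjugates of a component whose block has central defect. This gives (ii). Part (iii) follows from Theorem~\ref{thm:descent}.
\end{proof}

Let $N$ be the product of the components whose blocks are admissible, and let $u$ be the block of $\cO N$ covered by $b$. Modulo the centre of the layer $E(G)$, the group $D\cap E(G)$ is a direct product with one non-trivial factor for each component. So $G$ has at most $r$ components.

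\begin{prop}\label{prop:structure}
There is an absolute constant $c_3\geq2$ such that the following holds, with $\Lambda=\Lambda(c_3r)$. There is a normal subgroup $M$ of $G$ containing $N$ such that
\begin{enumerate}[\rm(i)]
\item $M/N$ is an $\ell'$-group, $M$ acts on $\cO Nu$ by inner automorphisms, and the block $v$ of $\cO M$ covered by $b$ extends $u$;
\item for each prime $t\neq\ell$, a Sylow $t$-subgroup of $G/M$ has an abelian series of weight dividing $4\Lambda^3(\ell^\Lambda-1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N'$ be the product of the remaining components, and let $S$ be a simple factor of $N'/Z(N')$. Inner, diagonal and field automorphisms generate a subgroup of index at most $6$ in $\Aut(S)$. This subgroup acts faithfully and semilinearly on the Chevalley Lie algebra over the field $\FF_{\ell^a}$ used to construct $S$. So $\Aut(S)$ has a faithful $\FF_\ell$-module of dimension at most $6a\dim\bK$, where $\bK$ is the algebraic group of $S$. By \cite[Table 3.3.1]{GLS} this is at most an absolute constant times the $\ell$-rank of $S$.

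In defining characteristic, a block of non-zero defect has full defect \cite[Theorem 6.18]{CE}. Hence the $\ell$-ranks of the factors $S$ add up to at most $r$. It follows that $\Aut(N')$ has a faithful $\FF_\ell$-module $\cV_1$ of dimension at most a constant times $r$. Put $\cV_2=O_\ell(G)/\Phi(O_\ell(G))$. As $O_\ell(G)\leq D$, we have $\dim\cV_2\leq r$.

Let $J$ be the normal subgroup of $G$ consisting of the elements which act trivially on $\cV_1\oplus\cV_2$ and as inner automorphisms on $\cO Nu$. It contains $N$. We claim that $J/N$ is solvable.

The group $J$ fixes each character in $\Irr(u)$. By Lemma~\ref{lem:minimal}(ii), the block of each component $K$ of $N$ has at least two characters trivial on $O_\ell(Z(K))$. These can be chosen independently in the different components to form characters in $\Irr(u)$. So $J$ normalises each component of $N$, and $J/NC_J(N)$ is solvable by Schreier's conjecture. An $\ell'$-element of $C_J(N)$ centralises the generalised Fitting subgroup $ZO_\ell(G)NN'$, and therefore lies in $Z$. Hence $C_J(N)/Z$ is an $\ell$-group, and the claim follows.

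Define $M$ by $M/N=O_{\ell'}(J/N)$. Then (i) follows from Lemma~\ref{lem:inner}(ii) and minimality.

Put $P=O_\ell(J/M)$ and $\cV_3=P/\Phi(P)$. As $v$ is $G$-stable, the normal $\ell$-subgroup $P$ of $G/M$ lies in $DM/M$. So $\dim\cV_3\leq r$. The group $J/M$ is solvable and $O_{\ell'}(J/M)=1$. By the Hall--Higman lemma, an $\ell'$-element of $J$ acting trivially on $\cV_3$ lies in $M$. A defect group of $u$ embeds in $D$, so it has at most $r$ generators. Now (ii) follows from Lemma~\ref{lem:weight}, applied with $\cV=\cV_1\oplus\cV_2\oplus\cV_3$.
\end{proof}

\section{Proof of main theorems}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:isolated}]
Take a minimal pair in the given class and apply Lemma~\ref{lem:minimal}(iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $B=\cO Gb$ with $(G,b)$ minimal. We keep the notation of Proposition~\ref{prop:structure}. Let $w$ be the $\ell'$-part of $4\Lambda^3(\ell^\Lambda-1)$, and put $y=y(c_2)$. Choose absolute constants $c_4$ and $c_5$ such that, for all $\ell$, $c_2y$ divides $c_4$ and $y(c_4)$ divides $c_5$. We shall rescale the elements of $G$ by roots of unity, first on $M$ and then on $G/M$.

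\smallskip
\emph{Step 1: rescaling $M$.} By Proposition~\ref{prop:admissible}(i), $\cG^{c_2}$ fixes every character in $\Irr(u)$. By Lemma~\ref{lem:inner}(i), for each $\gamma\in\cG^{c_2}$ there is a unique $\lambda_\gamma\in\Hom(M/N,\mu)$ such that
\[ {}^\gamma\psi=\lambda_\gamma\psi\quad\text{for all }\psi\in\Irr(v). \]
Since $v$ is $G$-stable, so is $\lambda_\gamma$. The map $\gamma\mapsto\lambda_\gamma$ is a cocycle. Lemma~\ref{lem:sah} gives a $G$-invariant $\eta\in\Hom(M/N,\mu)$ with $\lambda_\gamma^y={}^\gamma\eta/\eta$. Put
\[ \tilde M=\{(z,x)\in\mu\times M\mid z^y\eta(x)=1\}. \]
This is a finite normal subgroup of $\mu\times G$ which contains $N$ and maps onto $M$.

For $\psi\in\Irr(v)$ define $\tilde\psi\in\Irr(\tilde M)$ by $\tilde\psi(z,x)=z\psi(x)$. Then ${}^\gamma\tilde\psi=\varepsilon_\gamma\tilde\psi$, where $\varepsilon_\gamma(z,x)=\gamma(z)z^{-1}\lambda_\gamma(x)$. By the definition of $\tilde M$ we have $\varepsilon_\gamma^y=1$. So $\gamma$ fixes $\varepsilon_\gamma$, and $\gamma^y$ fixes $\tilde\psi$. Thus $\cG^{c_4}$ fixes every $\tilde\psi$.

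\smallskip
\emph{Step 2: the group $H$.} The quotient $(\mu\times G)/\tilde M$ is a central extension of $G/M$ by $(\mu\times M)/\tilde M\cong\mu$. By Proposition~\ref{prop:structure}(ii) and Lemma~\ref{lem:cover}, there is a finite subgroup $H$ of $\mu\times G$ which contains $\tilde M$ and maps onto $G$, such that the $\ell'$-elements of $H/\tilde M$ have order dividing $w$.

The map $(z,g)\mapsto zgb$ induces an isomorphism from a block algebra $\cO H\tilde b$ onto $\cO Gb$. It identifies the actions of $\ell$-subgroups, so it gives a basic Morita equivalence. The characters of $\tilde b$ are the maps $(z,g)\mapsto z\chi(g)$ with $\chi\in\Irr(b)$. Their constituents on $\tilde M$ are among the $\tilde\psi$.

\smallskip
\emph{Step 3: character values.} Put $\tau=\sigma^{4c_4\Lambda^4}$, so that $\tau\in\cG^{c_4}$. Let $m$ be the $\ell'$-part of $4\Lambda^3$. Each prime divisor $t$ of $m$ is at most $c_3r$, so $t-1$ divides $\Lambda$ and $t$ divides $\ell^\Lambda-1$. Hence $w=m(\ell^\Lambda-1)$ divides $\ell^{\Lambda m}-1$, and $\tau$ fixes $\mu_w$ pointwise.

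Let $h\in H$. By Clifford theory, the value at $h$ of a character of $\tilde b$ is a sum of numbers $\theta(h)$, where each $\theta$ is an extension of some $\tilde\psi$ to $\langle\tilde M,h\rangle$. We show that $\tau^{c_5\Lambda}$ fixes every such $\theta$.

For $\gamma\in\cG^{c_4}$ we have ${}^\gamma\theta=\xi_\gamma\theta$ for a unique linear character $\xi_\gamma$ of the cyclic group $\langle\tilde M,h\rangle/\tilde M$, and $\gamma\mapsto\xi_\gamma$ is a cocycle. By Step 2, $\tau$ fixes all linear characters of this group. By Lemma~\ref{lem:sah}, the $\ell'$-part of $\xi_\tau$ has order dividing $c_5$.

Let $x$ be the $\Lambda$-th power of the $\ell$-part of $h$. Since $N$ has at most $r$ components $K_i$, the element $x$ normalises each of them. The restriction of $\theta$ to $N$ lies in $\Irr(u)$. Its pull-back to $\prod_iK_i$ is a product of characters $\psi_i$ in admissible blocks. The pull-back of $\theta$ to $(\prod_iK_i)\rtimes\langle x\rangle$ is then a product of extensions of the $\psi_i$ to the groups $K_i\rtimes\langle x\rangle$ and a linear character of $\langle x\rangle$. By Proposition~\ref{prop:admissible}(ii) it is fixed by $\tau$. Gallagher's theorem now gives $\xi_\tau(x)=1$. So the $\ell$-part of $\xi_\tau$ has order dividing $\Lambda$.

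It follows that $\tau^{c_5\Lambda}$ sends $\theta$ to $\xi_\tau^{c_5\Lambda}\theta=\theta$. Hence $\sigma^{4c_4c_5\Lambda^5}$ fixes all irreducible characters of $\tilde b$. The theorem holds with $c=4c_3c_4c_5$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mf}]
All three statements are Morita invariant. So we may assume that $\sigma^n$ fixes every irreducible character of $B=\cO Gb$. Then $\sigma^n(b)=b$, and the identity map of $B$ induces $\chi\mapsto{}^{\sigma^n}\chi$. This proves (ii). It also proves (i), because the integers $m$ for which an algebra is Morita equivalent to its twist by $\sigma^m$ form a subgroup of $\ZZ$.

The irreducible Brauer characters of $b$ are fixed by $\sigma^n$ as well. So each simple $kGb$-module can be realised over $\FF_{\ell^n}$, and the algebra $\FF_{\ell^n}Gb$ is split. Gabriel's theorem gives (iii).
\end{proof}

We do not know the optimal growth of $n(r)$. The following example, in the spirit of \cite{BK,EiL}, gives a lower bound for Theorem~\ref{thm:main}.

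\begin{exa}
Let $t$ be an odd prime and let $t'$ be a prime with $t'\equiv1\pmod t$. Choose $\ell$ to be a primitive root modulo $t$ with $\ell\equiv1\pmod{t'}$. The Frobenius group $E_0=C_{t'}\rtimes C_t$ acts faithfully on $\FF_\ell^t$, so $E=E_0\times E_0$ acts faithfully on $D=\FF_\ell^{2t}$. Let $\kappa\in H^2(E,\mu)$ be inflated from a generator of $H^2(C_t\times C_t,\mu)$. It has order $t$. The twisted group algebra $B=\cO_\kappa(D\rtimes E)$ is a block algebra with defect group $D$, inertial quotient $E$ and K\"ulshammer--Puig class $\kappa$.

Suppose that $B$ is basic Morita equivalent to a block whose characters are fixed by $\sigma^n$. Then $B$ is basic Morita equivalent to its own twist by $\sigma^n$, so some automorphism of $E$ sends $\kappa$ to $\kappa^{\ell^n}$. Automorphisms of $E$ permute its two factors, and automorphisms of $E_0$ act trivially on $E_0/C_{t'}$. Hence $\ell^n\equiv\pm1\pmod t$, that is, $(t-1)/2$ divides $n$.

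So any integer which can replace $n(r)$ in Theorem~\ref{thm:main} is divisible by $(t-1)/2$ for every odd prime $t\leq r/2$. An integer $n$ has $n^{o(1)}$ divisors, so such integers grow faster than any power of $r$.
\end{exa}

\begin{thebibliography}{99}

\bibitem{BK} D. Benson and R. Kessar, Blocks inequivalent to their Frobenius twists, \emph{J. Algebra} 315 (2007).

\bibitem{BDR} C. Bonnaf\'e, J.-F. Dat and R. Rouquier, Derived categories and Deligne--Lusztig varieties II, \emph{Ann. of Math.} 185 (2017).

\bibitem{BR} C. Bonnaf\'e and R. Rouquier, Cat\'egories d\'eriv\'ees et vari\'et\'es de Deligne--Lusztig, \emph{Publ. Math. IH\'ES} 97 (2003).

\bibitem{Bo} S. Bouc, R\'esolutions de foncteurs de Mackey, \emph{Proc. Sympos. Pure Math.} 63, Amer. Math. Soc., 1998.

\bibitem{Br} M. Brou\'e, On Scott modules and $p$-permutation modules: an approach through the Brauer morphism, \emph{Proc. Amer. Math. Soc.} 93 (1985).

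\bibitem{CE} M. Cabanes and M. Enguehard, \emph{Representation theory of finite reductive groups}, Cambridge University Press, 2004.

\bibitem{Da} E. C. Dade, Block extensions, \emph{Illinois J. Math.} 17 (1973).

\bibitem{Di} F. Digne, Descente de Shintani et restriction des scalaires, \emph{J. London Math. Soc.} 59 (1999).

\bibitem{EEL} C. W. Eaton, F. Eisele and M. Livesey, Donovan's conjecture, blocks with abelian defect groups and discrete valuation rings, arXiv:1809.08152.

\bibitem{EL} C. W. Eaton and M. Livesey, Donovan's conjecture and blocks with abelian defect groups, arXiv:1803.03539.

\bibitem{EiL} F. Eisele and M. Livesey, Arbitrarily large Morita Frobenius numbers, arXiv:2006.13837.

\bibitem{FK} N. Farrell and R. Kessar, Rationality of blocks of quasi-simple finite groups, arXiv:1805.02015.

\bibitem{GLS} D. Gorenstein, R. Lyons and R. Solomon, \emph{The classification of the finite simple groups, Number 3}, Amer. Math. Soc., 1998.

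\bibitem{Ka} N. Kawanaka, Generalized Gelfand--Graev representations and Ennola duality, \emph{Adv. Stud. Pure Math.} 6 (1985).

\bibitem{Ke} R. Kessar, A remark on Donovan's conjecture, \emph{Arch. Math.} 82 (2004).

\bibitem{KP} B. K\"ulshammer and L. Puig, Extensions of nilpotent blocks, \emph{Invent. Math.} 102 (1990).

\bibitem{Ma} A. Marcus, On equivalences between blocks of group algebras: reduction to the simple components, \emph{J. Algebra} 184 (1996).

\bibitem{O1} OpenAI, Donovan's conjecture over algebraically closed fields, preprint, September 2026, github.com/openai/math.

\bibitem{O2} OpenAI, Integral Donovan finiteness over Witt vectors, preprint, September 2026, github.com/openai/math.

\bibitem{Pu} L. Puig, \emph{On the local structure of Morita and Rickard equivalences between Brauer blocks}, Progr. Math. 178, Birkh\"auser, 1999.

\bibitem{Ri} J. Rickard, Finite group actions and \'etale cohomology, \emph{Publ. Math. IH\'ES} 80 (1994).

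\bibitem{Ru} L. Ruhstorfer, Jordan decomposition for the Alperin--McKay conjecture, \emph{Adv. Math.} 394 (2022).

\bibitem{ST} A. A. Schaeffer Fry and J. Taylor, On self-normalising Sylow $2$-subgroups in type A, \emph{J. Lie Theory} 28 (2018).

\bibitem{TZ} P. H. Tiep and A. E. Zalesskii, Unipotent elements of finite groups of Lie type and realization fields of their complex representations, \emph{J. Algebra} 271 (2004).

\end{thebibliography}

\end{document}
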